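\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\fH}{\mathfrak H}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Sp}{\operatorname{Sp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Curves in a very general abelian variety]
{A lower bound $2^{g-o(g)}$ for the genus of curves in a very general abelian variety}
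\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every curve in a very general complex abelian variety of dimension $g$
is shown to have geometric genus at least $2^g(4g)^{-6\sqrt g}$. A bound
is also given for the number of points that a curve shares with a
subgroup generated by very general points.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $A$ be a very general complex abelian variety of dimension $g$.
Since $A$ is simple, two conditions on an integer $h$ are equivalent:
\begin{enumerate}
\item $A$ contains an integral curve of geometric genus at most $h$;
\item $A$ is a quotient of a Jacobian of dimension at most $h$.
\end{enumerate}
Let $\gamma(g)$ be the least such $h$. It does not depend on the type of
the polarization. One has $\gamma(g)=g$ for $g\le3$, and it is an old
problem to find how fast $\gamma(g)$ grows. We prove that, up to a
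subexponential factor, it grows at least as fast as $2^g$.

\begin{main}
For every $g\ge1$ one has
\[
\gamma(g)\ \ge\ \frac{2^g}{(4g)^{6\sqrt g}} .
\]
In particular, $\liminf\gamma(g)^{1/g}\ge2$.
\end{main}

The proof also gives a uniform statement of Mordell--Lang type. A curve
of geometric genus $h$ in $A$ contains at most $h\cdot2^{-g+o(g)}$
points of any coset of a subgroup generated by very general points. The
bound involves neither the rank of the subgroup nor the degree of the
curve (Theorem~\ref{thm:subgroups}).

The closest earlier result is Pirola's inequality $\gamma(g)>g(g-1)/2$,
obtained in \cite{Pirola95} from infinitesimal Abel--Jacobi invariants.
Curves of minimal genus in small dimension were studied by Bardelli,
Ciliberto and Verra \cite{BCV}. In the other direction, an intersection
of $g-1$ general translates of a theta divisor has genus
$1+(g-1)g!/2$. We do not close the gap between this number and our
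bound, and we do not decide whether $\gamma(g)$ grows faster than every
exponential.

For the \emph{degree} of curves in a very general principally polarized
abelian variety, an exponential lower bound was proved by Engel and
Schreieder \cite{ES}, using the multivariable degenerations of
\cite{EGFS}. It says nothing about the genus, since multiplication by an
integer produces curves of bounded genus and unbounded degree.

We argue by lowering the dimension and following what happens to the
curves. This general plan is due to Pirola \cite{Pirola89}, and Voisin
\cite{Voisin} and Martin \cite{Martin} used it to bound the gonality.
These authors specialize to non-simple abelian varieties. We use instead
Mumford's degenerations of torus rank one \cite{Mumford72,Mumford83},
together with the usual tropical picture of a degenerating curve as a
graph with piecewise linear functions, as in \cite{MZ}. The steps are as
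follows.
\begin{enumerate}
\item A degeneration of rank one has an abelian part $B$ and a shift
$b\in B$. Every point acquires a height on a circle, and a curve breaks
into finitely many curves in $B$, each sitting at one height.
\item A marked point at any other height leaves two traces on the curves
in $B$. So the number of marked points doubles, except that each new
component may absorb one of them. The genus bounds both the number of
components and the final number of points.
\item The difficulty is at the start, when there are few marked points
and a few components can absorb them all. We show that if
$\gamma(n+1)<2\gamma(n)$, then in dimension $n$ one can mark on the
order of $\sqrt n$ points and prescribe their heights for on the order
of $\sqrt n$ consecutive degenerations. This step is responsible for the
base $2$.
\end{enumerate}
We work over $\C$. Polarizations are principal until
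Section~\ref{sec:additions}.

\section{Heights and very general points}\label{sec:heights}

\begin{notation}
For $\tau$ in the Siegel half-space $\fH_n$ put
$A_\tau=\C^n/(\Z^n+\tau\Z^n)$. Its principal polarization is represented
by the form
\[
\omega_\tau=\frac i2\sum_{l,m}\big((\Im\tau)^{-1}\big)_{lm}\,
dz_l\wedge d\bar z_m .
\]
Let $\cX_{n,j}$ be the connected complex manifold of pairs $(\tau,b)$
with $b=(b_1,\dots,b_j)\in A_\tau^j$. For $\nu\in\Z^j$ write
$\nu\cdot b=\sum\nu_lb_l$. The words ``almost every'' refer to Lebesgue
measure.
\end{notation}

\begin{defn}
The \emph{heights} of the point $[x+\tau y]\in A_\tau$, where
$x,y\in\R^n$, are the classes $\hgt_l=y_l\in\R/\Z$, $1\le l\le n$.
\end{defn}

\begin{defn}
From now on a \emph{curve in} $A_\tau$ is a morphism
$f:C\to A_\tau$ from a nonempty smooth projective curve, possibly
disconnected, which is non-constant on every component. Its
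\emph{genus} is the sum of the genera of the components. Its
\emph{degree} is $\int_Cf^*\omega_\tau$.
\end{defn}

A stable map of arithmetic genus $h$ and degree $d>0$ gives a curve of
genus at most $h$ with the same degree and image: normalize, and discard
the contracted components. We will use the properness of the spaces of
pointed stable maps to the fibers of a projective morphism \cite{AO}.

Fix $h$, $d>0$ and a finite, possibly empty, set $S\subset\Z^j$. Consider
the pairs $(\tau,b)$ for which some stable map to $A_\tau$ of genus $h$
and degree $d$ has a translate of $S\cdot b$ in its image. By properness
they form a closed analytic subset $Z(h,d,S)\subset\cX_{n,j}$.

\begin{defn}\label{defn:vg}
A pair $(\tau,b)$ is \emph{very general} if it lies in no $Z(h,d,S)$
different from $\cX_{n,j}$, and the Hodge group of $A_\tau$ is the whole
symplectic group.
\end{defn}

The condition on the Hodge group also fails only on a countable union of
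proper analytic subsets \cite[Ch.~17]{BL}, and it implies that $A_\tau$
is simple. Hence almost every pair is very general.

\begin{rem}\label{rem:gamma}
If a very general $A_\tau$ has a connected curve of genus $h$ and degree
$d$, then every $A_{\tau_1}$, $\tau_1\in\fH_n$, has a curve of genus at
most $h$ and degree $d$. So the least genus of a curve is the same
number $\gamma(n)\ge1$ for all very general $\tau$.
\end{rem}

\section{Degenerations of rank one}\label{sec:degeneration}

\begin{setup}\label{setup}
Let $n\ge2$. Write $z=(z_1,z')\in\C\times\C^{n-1}$ and
\[
\tau=\begin{pmatrix}t&{}^t\zeta\\ \zeta&\tau'\end{pmatrix},\qquad
s=(\Im\tau')^{-1}\Im\zeta,\qquad T=\Im t-s\cdot\Im\zeta .
\]
Then $(\tau',\zeta,\Re t,T)$ identifies $\fH_n$ with
$\fH_{n-1}\times\C^{n-1}\times\R\times\R_{>0}$.

Let $\Lambda_0$ be the group generated by $\Z^n$ and the last $n-1$
columns of $\tau$, and put $G=\C^n/\Lambda_0$. This group does not depend
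on $t$. The projection $z\mapsto z'$ induces a homomorphism
\[
\rho:G\to B=A_{\tau'} .
\]
An element of $\Lambda_0$ with $z'=0$ is an integer multiple of
$(1,0)$. Put $\varphi(z)=z_1-s\cdot z'$. The function $u=\Im\varphi$
vanishes on $\Lambda_0$, so it is a pluriharmonic homomorphism $G\to\R$.

Let $\lambda\in G$ be the class of the first column of $\tau$, and put
$b_*=[\zeta]\in B$. Then
\[
A_\tau=G/\Z\lambda,\qquad \rho(\lambda)=b_*,\qquad u(\lambda)=T,\qquad
\hgt_1=u/T\bmod\Z .
\]
Inverting $\Im\tau$ in block form gives
\begin{equation}\label{eq:omega}
\omega_\tau=\frac i{2T}\,d\varphi\wedge d\bar\varphi+\rho^*\omega_{\tau'} .
\end{equation}
\end{setup}

We now fix $\tau',\zeta,\Re t$, let $T$ run through a sequence
$T_k\to\infty$, and denote the resulting abelian varieties by $A_k$.

\begin{thm}\label{thm:limit}
Suppose that $b_*$ is not torsion and that all $A_k$ are simple. Let
$f_k:C_k\to A_k$ be connected curves of genus $h$ and degree $d$. For
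$\alpha$ in a finite set $I$, let $p_{k,\alpha}\in G$ be a point whose
image in $A_k$ lies on $f_k(C_k)$. Suppose that
\[
u(p_{k,\alpha})/T_k\to e_\alpha\in\R,\qquad
\rho(p_{k,\alpha})\to y_\alpha\in B,
\]
and that the $e_\alpha$ are distinct modulo $\Z$. Then there is a curve
$f':D_1\sqcup\dots\sqcup D_c\to B$ with $c$ components, of genus at most
$h$ and degree at most $d$, such that:
\begin{enumerate}
\item at least $2|I|-c$ triples $(\alpha,i,\nu)$, with $\nu\in\Z$ and
$|\nu|\le|e_\alpha|+d+1$, satisfy $y_\alpha+\nu b_*\in f'(D_i)$;
\item if the $y_\alpha$ are distinct modulo $\Z b_*$, then $|I|\le2h$.
\end{enumerate}
\end{thm}

\begin{proof}
We pass to subsequences freely. Since $A_k$ is simple, $f_k^*$ is
injective on holomorphic 1-forms. Thus $h\ge2$ and $f_k^*d\varphi\ne0$.

Mark on $C_k$ one point over the image of each $p_{k,\alpha}$. These
points are distinct for large $k$, because their first heights are. We
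may assume that the marked curves converge to a stable marked curve
$C_\infty$. Let $\Gamma$ be its dual graph, and let $C_v$ be the
normalized component of a vertex $v$.

We use the standard description of the deformations of $C_\infty$
\cite[Ch.~XI]{ACG}. Near the node of an edge $\epsilon$, the curve $C_k$
is given by $ww'=t_{k,\epsilon}$, $|w|,|w'|<2$, with
$t_{k,\epsilon}\to0$. These neighborhoods are disjoint and contain no
marked points. Call the annulus $|w|,|w'|\le1$ the \emph{neck} of
$\epsilon$. The closure of the complement of the necks has one component
for each vertex $v$, which we call the \emph{piece} of $v$. The pieces
converge smoothly, with their complex structures, to compact subsurfaces
of the $C_v$.

Let $\tilde C_k=C_k\times_{A_k}G$. It is a $\Z$-cover of $C_k$, possibly
disconnected. We regard $u$ and $\rho$ as maps on $\tilde C_k$, and
$p_{k,\alpha}$ as a point of $\tilde C_k$.

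\smallskip
\emph{Step 1: the pieces.} By \eqref{eq:omega}, the $L^2$-norm of
$f_k^*d\varphi$ is $O(T_k^{1/2})$, and the $L^2$-norm of $f_k^*dz'$ is
bounded. By the mean value inequality, $du/T_k$ tends to zero uniformly
on the pieces. Its periods are integers, so for large $k$ they vanish on
every piece, and hence on every neck. Thus $\tilde C_k$ is made of copies
of the pieces and necks, glued according to a $\Z$-cover
$\tilde\Gamma_k$ of $\Gamma$. The oscillation of $u/T_k$ on each copy of
a piece tends to zero.

We may assume that the forms $f_k^*dz'$ converge locally uniformly away
from the nodes. The limits are square integrable, so they extend
holomorphically to the $C_v$.

\smallskip
\emph{Step 2: the necks.} It follows that the period of $f_k^*dz'$ around
a neck tends to zero. The core of the neck lifts to a loop in $G$, so
this period lies in the lattice of $B$. It is therefore zero for large
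$k$. By Setup~\ref{setup}, the period $m_\epsilon$ of $f_k^*d\varphi$
around the neck is then an integer.

Let $M_\epsilon=-\frac1{2\pi}\log|t_{k,\epsilon}|$. Expand
$f_k^*d\varphi$ in a Laurent series in $w$. The mean values of $u$ on the
two boundary circles of a copy of the neck differ by
$\pm m_\epsilon M_\epsilon$, and the integral of
$\frac i2d\varphi\wedge d\bar\varphi$ over the neck is at least
$m_\epsilon^2M_\epsilon$. As $|m_\epsilon|\le m_\epsilon^2$, formula
\eqref{eq:omega} gives
\begin{equation}\label{eq:variation}
\sum_{\epsilon\in\Gamma}|m_\epsilon|M_\epsilon/T_k\le d .
\end{equation}
So the monodromy of $\tilde\Gamma_k$ along each simple cycle of $\Gamma$
is bounded, and we may identify all $\tilde\Gamma_k$ with one cover
$\tilde\Gamma$. Write $v\mapsto v+\nu$ for the action of $\nu\in\Z$.
Choose the identifications so that $u/T_k$ stays bounded on the piece of
one vertex. By \eqref{eq:variation} it then stays bounded on the piece of
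every vertex $v\in\tilde\Gamma$, and we may assume that it tends to a
constant $\sigma(v)$ there. One has $\sigma(v+1)=\sigma(v)+1$. The point
$p_{k,\alpha}$ lies, for large $k$, in the piece of a fixed vertex
$v_\alpha$, and $\sigma(v_\alpha)=e_\alpha$.

\smallskip
\emph{Step 3: the limit in $B$.} Since $B$ is compact, we may assume that
$\rho$ converges on the piece of each $v\in\tilde\Gamma$. By Step 1 the
limit extends to a morphism $\rho_v:C_v\to B$. We have
$\rho_{v+1}=\rho_v+b_*$ and $y_\alpha\in\rho_{v_\alpha}(C_{v_\alpha})$.

These morphisms agree at the nodes. Indeed, by Step 2, on a copy of a
neck $\rho$ lifts to a holomorphic map to $\C^{n-1}$. This map has the
same mean value on the two boundary circles. The images of the two mean
values in $B$ converge to the values of the two morphisms at the node.

Call $v$ \emph{active} if $\rho_v$ is non-constant. A \emph{cluster} is a
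connected component of the subgraph of $\tilde\Gamma$ spanned by the
inactive vertices. On a cluster all the $\rho_v$ have one value $y$, and
$y\in\rho_{v'}(C_{v'})$ for every active neighbor $v'$ of the cluster.
Since $b_*$ is not torsion, a cluster cannot contain two vertices of one
$\Z$-orbit. Hence it is finite and maps isomorphically to its image in
$\Gamma$.

\smallskip
\emph{Step 4: the maximum principle.} Given a cluster, let
$U_k\subset\tilde C_k$ be the union of its pieces and of all necks
adjacent to them. This is a compact connected surface on which $u$ is
harmonic and non-constant. So its boundary is nonempty, and the extrema
of $u$ are attained there. The boundary lies in the pieces of the active
neighbors. Thus the cluster has active neighbors, and for each of its
vertices $v$
\begin{equation}\label{eq:max}
\min_{v'}\sigma(v')\le\sigma(v)\le\max_{v'}\sigma(v'),
\end{equation}
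where $v'$ runs through these neighbors.

In particular, active vertices exist. Let $v_1,\dots,v_c$ represent their
orbits, with $0\le\sigma(v_i)<1$. Put $D_i=C_{v_i}$, and let $f'$ be
$\rho_{v_i}$ on $D_i$. The degree of $f'$ is at most $d$ by
\eqref{eq:omega} and Fatou's lemma. The genus formula for $C_\infty$
gives
\begin{equation}\label{eq:genus}
b_1(\Gamma)+\sum_i g(D_i)\le h .
\end{equation}

\smallskip
\emph{Step 5: counting.} If $v_\alpha$ is active, associate to $\alpha$
the vertex $v_\alpha$. Otherwise associate to $\alpha$ all active
neighbors of the cluster of $v_\alpha$. If $v_i-\nu$ is associated to
$\alpha$, then $y_\alpha+\nu b_*\in f'(D_i)$. This vertex is joined to
$v_\alpha$ by a path whose edges have distinct images in $\Gamma$. So
$|\sigma(v_i)-\nu-e_\alpha|\le d$ by \eqref{eq:variation}, which gives the
bound on $\nu$.

Call $\alpha$ \emph{free} if $e_\alpha\notin\sigma(v_i)+\Z$ for all $i$.
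At most $c$ indices are not free. Every index has an associated vertex. If
$\alpha$ is free, then $v_\alpha$ is inactive, and by \eqref{eq:max} there
are at least two associated vertices. This proves (i).

Let $q$ be the number of free indices. Under the hypothesis of (ii), their
clusters have disjoint images in $\Gamma$. Each of these $q$ images is
joined by at least two edges to the images of the $c$ vertices $v_i$.
Hence $b_1(\Gamma)\ge q-c$. Every $g(D_i)$ is positive, so
\eqref{eq:genus} gives $q\le h$ and $c\le h$. Therefore
$|I|\le q+c\le2h$.
\end{proof}

\section{Points with prescribed heights}\label{sec:prescribed}

In this section we show that if curves of some genus join two general
points, then they also pass through many points whose first few heights
are prescribed.

\begin{setup}\label{setup:family}
Let $\tau\in\fH_n$ be very general and $A=A_\tau$. Let $\pi:\cC\to Q$ be a
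smooth projective family of connected curves over a smooth irreducible
variety. Let $F:\cC\to A$ be a morphism whose restrictions to the fibers
are curves of genus $h$ and degree $d$. Assume that the difference map
\[
\cC\times_Q\cC\to A,\qquad(x,y)\mapsto F(x)-F(y),
\]
is dominant. Let $K,L\ge1$ be integers with $n>2K(L+1)$. Denote by
$Y\subset A^K$ the closure of the image of the $K$-fold fiber product of
$\cC$ over $Q$. It is irreducible.
\end{setup}

\begin{lem}\label{lem:forms}
There are linearly independent holomorphic 1-forms $\xi_1,\dots,\xi_L$ on
$A$ such that
$\Omega=\bigwedge_{a=1}^K\bigwedge_{l=1}^L\mathrm{pr}_a^*\xi_l$ is not
identically zero on the smooth locus of $Y$.
\end{lem}

\begin{proof}
Choose a point $(x_0,y_0)$ at which the difference map is a submersion.
Let $C$ be the fiber of $\pi$ containing $x_0$ and $y_0$, and let $\Sigma$
be the tangent space of $Q$ at the point under $C$. For each $x\in C$
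choose a splitting of $d\pi:T_x\cC\to\Sigma$. Composing it with $dF$ gives
a linear map $P_x:\Sigma\to\C^n$. The tangent lines of $C$ at $x_0$ and
$y_0$ contribute at most two dimensions, so
\begin{equation}\label{eq:rank}
\rk(P_{x_0}-P_{y_0})\ge n-2 .
\end{equation}

Put $m=K(L+1)$. We claim that for $0\le k\le K$ there are points
$x_1,\dots,x_k\in C$ such that every nontrivial linear combination of
$P_{x_1},\dots,P_{x_k}$ has rank at least $m-k$. For $k=0$ there is nothing
to prove. Given $x_1,\dots,x_k$ with $k<K$, consider the Zariski closed
subset $Z\subset C\times\mathbb P^k$ of points $(x,[c_0:\dots:c_k])$ for
which
\[
c_0\,dF+\sum_{a=1}^kc_aP_{x_a}\circ d\pi\ :\ T_x\cC\to\C^n
\]
has rank less than $m-k$. By the inductive hypothesis $c_0\ne0$ on $Z$. So
the image of $Z$ in $\mathbb P^k$ is complete and lies in an affine space.
It is therefore finite.

Suppose that $Z$ maps onto $C$. As $C$ is irreducible, $Z$ then contains
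$C\times\{c\}$ for one point $c$. So there is a single linear map $P$ with
$\rk(P_x-P)\le m-1$ for all $x$. This gives
$\rk(P_{x_0}-P_{y_0})\le2m-2<n-2$, contrary to \eqref{eq:rank}. Hence we
can choose $x_{k+1}$ outside the image of $Z$. Restriction to the chosen
splitting lowers ranks by at most one, and the claim follows.

Thus every nontrivial combination of $P_{x_1},\dots,P_{x_K}$ has rank at
least $KL$. For a nonzero matrix $(c_{al})$, the equation
\[
\sum_{l=1}^L\xi_l\circ\Big(\sum_{a=1}^Kc_{al}P_{x_a}\Big)=0
\]
therefore defines a subspace of codimension at least $KL$ in the space of
all $L$-tuples $(\xi_l)$ of linear forms on $\C^n$. Up to scalars, these
matrices form a variety of dimension $KL-1$. So for a general tuple the
$KL$ forms $\xi_l\circ P_{x_a}$ on $\Sigma$ are linearly independent. The
pullback of $\Omega$ to the fiber product is then nonzero at
$(x_1,\dots,x_K)$, and hence on a dense open set.
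\end{proof}

\begin{thm}\label{thm:heights}
In Setup~\ref{setup:family}, for every $\eta\in(\R/\Z)^{K\times L}$ there
is a curve in $A$ of genus at most $h$ and degree $d$ whose image contains
points $x_1,\dots,x_K$ with $\hgt_l(x_a)=\eta_{al}$ for all $a\le K$ and
$l\le L$.
\end{thm}

\begin{proof}
For a tuple $\xi=(\xi_1,\dots,\xi_L)$ of classes in $H^1(A,\C)$ put
\[
\Phi(\xi)=[Y]\cup\bigwedge_{a,l}\mathrm{pr}_a^*\xi_l\ \in\ H^*(A^K,\C).
\]
For the tuple of Lemma~\ref{lem:forms} we have $\Phi(\xi)\ne0$. Indeed, if
$\kappa$ is a K\"ahler form on $A^K$, then
$\int_Y\Omega\wedge\bar\Omega\wedge\kappa^{\dim Y-KL}\ne0$.

The Hodge class $[Y]$ is invariant under the Hodge group of $A$, acting
diagonally, and so under $\Sp(H^1(A,\C))$. By Witt's theorem this group is
transitive on the linearly independent $L$-tuples that span an isotropic
subspace. Both $\xi$ and $(d\hgt_1,\dots,d\hgt_L)$ are such tuples. Hence
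$\Phi(d\hgt_1,\dots,d\hgt_L)\ne0$.

It follows that the map $Y\to(\R/\Z)^{K\times L}$ given by the heights is
surjective. Otherwise the top cohomology class of this torus would be
represented by a form supported away from the compact image of $Y$, and the
above product would vanish.

Finally, the $K$-tuples that lie on the image of a stable map of genus $h$
and degree $d$ form a closed subset of $A^K$. This subset contains $Y$.
\end{proof}

\section{The doubling construction}\label{sec:doubling}

We first introduce a statement that can be carried from one dimension to
the next.

\begin{defn}\label{defn:P}
Let $h,n,K\ge1$, $j\ge0$ and $0\le r\le n$ be integers, and let $N\in\R$.
We say that $P_h(n,j,K,r;N)$ holds if there is a constant $R$ with the
following property. For almost every
$(\tau,b,\eta)\in\cX_{n,j}\times(\R/\Z)^{K\times r}$ there exist
\begin{enumerate}
\item a curve $f:C\to A_\tau$ of genus at most $h$ and degree at most $R$,
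with components $C_i$, and
\item points $x_1,\dots,x_K\in A_\tau$ with $\hgt_l(x_a)=\eta_{al}$ for
$l\le r$,
\end{enumerate}
such that at least $N$ triples $(i,a,\nu)$, with
$\nu\in\Z^j\cap[-R,R]^j$, satisfy
\[
x_a+\nu\cdot b\in f(C_i).
\]
We call these triples \emph{incidences}.
\end{defn}

\begin{lem}\label{lem:one}
$P_h(n,j,K,r;N)$ implies $P_h(n,j,1,n;N/K)$.
\end{lem}

\begin{proof}
Keep a point $x_a$ that occurs in the largest number of incidences.
Translating it together with the curve gives it any heights we wish.
\end{proof}

\subsection{Lowering the dimension}

\begin{thm}\label{thm:step}
Suppose that $P_h(n,j,K,r;N)$ holds with $n\ge2$ and $r\ge1$. Then:
\begin{enumerate}
\item $P_h\big(n-1,\,j+1,\,K,\,r-1;\ 2N-h/\gamma(n-1)\big)$ holds;
\item if $K=1$, then $N\le2h$.
\end{enumerate}
\end{thm}

\begin{proof}
We change coordinates on the space of all $(\tau,b,\eta)$, using
Setup~\ref{setup}. Let $\tilde b_l=[x+\tau y]\in G$ be the lift of $b_l$
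with $y_1\in[0,1)$. Put
\[
\beta_l=y_1,\qquad \delta_l=x_1\bmod\Z,\qquad
b'_l=\rho(\tilde b_l)=[x'+\tau'y'+\beta_l\zeta]\in B .
\]
For fixed $\tau$, the map $b_l\mapsto(\beta_l,\delta_l,b'_l)$ is a measure
preserving bijection of $A_\tau$ with $[0,1)\times\R/\Z\times B$. Next, let
$e_a\in[0,1)$ represent $\eta_{a1}$, and put
\[
\eta'_{al}=\eta_{a,l+1}+e_as_l,\qquad 1\le l\le r-1 .
\]
Since $\zeta-\tau's$ is real, these numbers have the following meaning. If
$x_a\in A_\tau$ has the heights prescribed by $\eta$, and $\tilde x_a\in G$
is its lift with $u(\tilde x_a)=e_aT$, then $\rho(\tilde x_a)$ has the
heights prescribed by $\eta'$.

We have obtained three groups of coordinates,
\[
(\tau',\zeta,b',\eta'),\qquad(\Re t,\beta,\delta,e),\qquad T,
\]
with the same null sets as the original ones. By Fubini's theorem, for
almost every value of the first group we can choose the second group so
that
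\begin{itemize}
\item the numbers $1,e_1,\dots,e_K,\beta_1,\dots,\beta_j$ are linearly
independent over $\Q$;
\item for almost every $T$, the variety $A_\tau$ is simple and the data of
Definition~\ref{defn:P} exist.
\end{itemize}
Discarding another null set, we may assume that $\tau'$ is very general and
that $b'_1,\dots,b'_j,b_*$ are linearly independent over $\Z$.

Choose a sequence $T_k\to\infty$ of such values of $T$. After passing to a
subsequence, the number of components, their genera and degrees, and the
set of incidences do not depend on $k$. We may also assume that
$\rho(\tilde x_a)$ converges to a point $x'_a\in B$. This point has the
heights prescribed by $\eta'$.

Fix a component $C_i$. Let $I_i$ be the set of pairs $\alpha=(a,\nu)$ such
that $(i,a,\nu)$ is an incidence, and put
$p_{k,\alpha}=\tilde x_a+\nu\cdot\tilde b$. The limits that occur in
Theorem~\ref{thm:limit} are
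\[
e_\alpha=e_a+\nu\cdot\beta,\qquad y_\alpha=x'_a+\nu\cdot b' .
\]
The $e_\alpha$ are distinct modulo $\Z$, and $|e_\alpha|\le1+jR$. The
theorem gives a curve in $B$ with $c_i$ components. It also gives at least
$2|I_i|-c_i$ distinct incidences of these components with points
\[
x'_a+\nu\cdot b'+\nu_*b_*,\qquad|\nu_*|\le(j+1)R+2 .
\]
Take the disjoint union of these curves over all $i$. It has genus at most
$h$ and degree at most $R$. Each of its components has genus at least
$\gamma(n-1)$, so $\sum c_i\le h/\gamma(n-1)$. This proves (i), with $b_*$
as the new last member of the tuple $b'$.

If $K=1$, the points $y_\alpha$, $\alpha\in I_i$, are distinct modulo
$\Z b_*$. Then $|I_i|\le2g(C_i)$ by Theorem~\ref{thm:limit}(ii). Summing
over $i$ proves (ii).
\end{proof}

\begin{notation}
Put $\psi(n)=2^n/\gamma(n)$ and $\Psi(n)=\max_{1\le m\le n}\psi(m)$. Since
$\gamma(1)=1$, we have $\Psi(n)\ge2$.
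\end{notation}

Applying Theorem~\ref{thm:step}(i) $\ell$ times, starting in dimension $n$,
replaces $N$ by
\begin{equation}\label{eq:iterate}
2^\ell\Big(N-\frac h{2^n}\sum_{m=n-\ell}^{n-1}\psi(m)\Big).
\end{equation}

\begin{lem}\label{lem:bottom}
If $n\ge2$ and $P_h(n,j,1,n;N)$ holds, then
\[
N\le\frac h{2^n}\,(n+2)\,\Psi(n-1).
\]
\end{lem}

\begin{proof}
Take $\ell=n-2$ in \eqref{eq:iterate}. By Theorem~\ref{thm:step}(ii) the
result is at most $2h$. Thus
$N\le2^{-n}h\,\big(8+\sum_{m=2}^{n-1}\psi(m)\big)$. It remains to note that
$8\le4\Psi(n-1)$.
\end{proof}

\subsection{Starting the process}

\begin{lem}\label{lem:start}
Suppose that $h=\gamma(n+1)<2\gamma(n)$, and let $K,L\ge1$ satisfy
$n>2K(L+1)$. Then $P_h(n,0,K,L;K)$ holds.
\end{lem}

\begin{proof}
By Remark~\ref{rem:gamma}, all principally polarized abelian varieties of
dimension $n+1$ have curves of genus at most $h$ and of one fixed degree.
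On a connected curve in a simple abelian variety, $\hgt_1$ is locally a
non-constant harmonic function. So it is an open map to $\R/\Z$, and hence
surjective. This shows that $P_h(n+1,0,2,1;2)$ holds.

Now apply Theorem~\ref{thm:step}(i). Since $4-h/\gamma(n)>2$, we obtain
$P_h(n,1,2,0;3)$, with some constant $R$. For very general
$\tau\in\fH_n$, a curve of genus at most $h<2\gamma(n)$ in $A_\tau$ is
connected. Two of the three incidences involve the same point $x_a$.
Therefore, for almost every $\tau$ and almost every $b\in A_\tau$, some
nonzero integer multiple of $b$ lies in $f(C)-f(C)$, where
$f:C\to A_\tau$ is a connected curve of genus at most $h$ and degree at
most $R$.

Fix such a very general $\tau$. These curves are the members of countably
many algebraic families over smooth irreducible bases. If none of the
families had a dominant difference map, the union of the sets $f(C)-f(C)$
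would be a null set. So would be its preimages under multiplication by
nonzero integers, a contradiction. Hence one family is as in
Setup~\ref{setup:family}, and Theorem~\ref{thm:heights} gives the required
curves and points.
\end{proof}

\subsection{The genus bound}

\begin{lem}\label{lem:recursion}
Let $L\ge1$ and $n>8L(L+1)$. If $\psi(n+1)>\Psi(n)$, then
\[
\psi(n+1)\le4(n+1)\,\Psi(n-L-1).
\]
\end{lem}

\begin{proof}
Put $h=\gamma(n+1)$ and $K=4L$. The inequality $\psi(n+1)>\psi(n)$ means
that $h<2\gamma(n)$. So $P_h(n,0,K,L;K)$ holds by Lemma~\ref{lem:start}.
Apply Theorem~\ref{thm:step}(i) $L$ times, and then Lemma~\ref{lem:one}. By
\eqref{eq:iterate} we obtain $P_h(n-L,L,1,n-L;N)$ with
\[
N=2^L\Big(1-\frac h{2^n}\cdot\frac{\Psi(n)}4\Big).
\]
Lemma~\ref{lem:bottom}, in dimension $n-L$, gives
$N\le2^{L-n}h\,(n+1)\,\Psi(n-L-1)$. Multiplying by $2^{n-L+1}/h$, we find
\[
\psi(n+1)\le\tfrac12\Psi(n)+2(n+1)\,\Psi(n-L-1).
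\]
Since $\Psi(n)<\psi(n+1)$, the lemma follows.
\end{proof}

\begin{thm}\label{thm:final}
For all $g\ge1$ one has $\Psi(g)\le(4g)^{6\sqrt g}$. In particular, the
Main Theorem holds for principal polarizations.
\end{thm}

\begin{proof}
For $g\le36$ we have $\Psi(g)\le2^g\le2^{6\sqrt g}$. Let $g>36$ and argue by
induction. There is nothing to prove if $\Psi(g)=\Psi(g-1)$, so assume that
$\Psi(g)=\psi(g)>\Psi(g-1)$.

Put $L=\lfloor\sqrt g/3\rfloor-1$. Then $L\ge1$ and
$8L(L+1)<8g/9\le g-1$. Lemma~\ref{lem:recursion} gives
$\Psi(g)\le4g\,\Psi(g')$, where
\[
g'=g-L-2\le g-\sqrt g/3\le(\sqrt g-1/6)^2 .
\]
Therefore $\Psi(g)\le4g\cdot(4g)^{6\sqrt g-1}$.
\end{proof}

\section{Additions}\label{sec:additions}

\subsection{Other polarizations}

A very general abelian variety with a polarization of any given type is
isogenous to a very general principally polarized one. There are isogenies
in both directions, and composing a curve with an isogeny does not change
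its genus. So the least genus is $\gamma(g)$ for every type of
polarization. This completes the proof of the Main Theorem.

\subsection{Subgroups generated by very general points}

\begin{thm}\label{thm:subgroups}
Let $g\ge2$, and let $(\tau,b)\in\cX_{g,j}$ be very general. An integral
curve of geometric genus $h$ in $A_\tau$ meets each coset of the subgroup
$\Z b_1+\dots+\Z b_j$ in at most
\[
h\cdot2^{-g}(4g)^{6\sqrt g+1}
\]
points.
\end{thm}

\begin{proof}
Suppose that the curve has degree $d$ and contains a translate of
$S\cdot b$, where $S\subset\Z^j$ is finite. By Definition~\ref{defn:vg},
$Z(h,d,S)=\cX_{g,j}$. Hence $P_h(g,j,1,0;|S|)$ holds. Lemmas~\ref{lem:one}
and~\ref{lem:bottom} give $|S|\le2^{-g}h\,(g+2)\,\Psi(g-1)$, and we conclude
by Theorem~\ref{thm:final}.
\end{proof}

\section{Examples}

\begin{exmp}
Let $n=2$, and let $C_k$ be the theta divisor of $A_k$, a curve of genus
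$2$. Its stable limit is the elliptic curve $B$ with two points differing by
$b_*$ identified. The graph $\tilde\Gamma$ of Theorem~\ref{thm:limit} is an
infinite chain of active vertices, and $c=1$. Now mark a point whose limit
height differs from those of the active vertices. This inserts a rational
component at the node. The new vertex is a cluster with two active
neighbors, which account for the two incidences of the marked point.
\end{exmp}

\begin{exmp}
The factor $(4g)^{6\sqrt g}$ has not been optimized, and in small dimension
the Main Theorem is weaker than Pirola's bound. For $g=10^4$ Pirola's bound
is about $5\cdot10^7$, while the Main Theorem gives $\gamma(g)>2^{800}$.
\end{exmp}

\begin{thebibliography}{EGFS25}

\bibitem[AO01]{AO}
D.~Abramovich and F.~Oort, \emph{Stable maps and Hurwitz schemes in mixed
characteristics}, Contemp. Math. \textbf{276} (2001), 89--100.

\bibitem[ACG11]{ACG}
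E.~Arbarello, M.~Cornalba and P.~Griffiths, \emph{Geometry of algebraic
curves, Volume II}, Springer, 2011.

\bibitem[BCV95]{BCV}
F.~Bardelli, C.~Ciliberto and A.~Verra, \emph{Curves of minimal genus on a
general abelian variety}, Compositio Math. \textbf{96} (1995), 115--147.

\bibitem[BL04]{BL}
C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, 2nd ed.,
Springer, 2004.

\bibitem[EGFS25]{EGFS}
P.~Engel, O.~de Gaay Fortman and S.~Schreieder, \emph{Matroids and the
integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[ES26]{ES}
P.~Engel and S.~Schreieder, \emph{On the degree of subvarieties on abelian
varieties}, arXiv:2606.31894.

\bibitem[Mar20]{Martin}
O.~Martin, \emph{On a conjecture of Voisin on the gonality of very general
abelian varieties}, Adv. Math. \textbf{369} (2020), 107173.

\bibitem[MZ08]{MZ}
G.~Mikhalkin and I.~Zharkov, \emph{Tropical curves, their Jacobians and theta
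functions}, Contemp. Math. \textbf{465} (2008), 203--230.

\bibitem[Mum72]{Mumford72}
D.~Mumford, \emph{An analytic construction of degenerating abelian varieties
over complete rings}, Compositio Math. \textbf{24} (1972), 239--272.

\bibitem[Mum83]{Mumford83}
D.~Mumford, \emph{On the Kodaira dimension of the Siegel modular variety},
Lecture Notes in Math. \textbf{997}, Springer, 1983, 348--375.

\bibitem[Pir89]{Pirola89}
G.~P.~Pirola, \emph{Curves on generic Kummer varieties}, Duke Math. J.
\textbf{59} (1989), 701--708.

\bibitem[Pir95]{Pirola95}
G.~P.~Pirola, \emph{Abel--Jacobi invariant and curves on generic abelian
varieties}, Abelian varieties (Egloffstein, 1993), de Gruyter, 1995,
237--250.

\bibitem[Voi18]{Voisin}
C.~Voisin, \emph{Chow rings and gonality of general abelian varieties}, Ann.
H. Lebesgue \textbf{1} (2018), 313--332.

\end{thebibliography}

\end{document}
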